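\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{{\rm d}}

\title[Bounded quadratic systems]
{Bounded quadratic systems\\ have at most two limit cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a planar quadratic system whose forward orbits are all
bounded has at most two limit cycles. This bound is sharp. It confirms a
conjecture of Perko and gives the Hilbert number of this class of systems.
We also prove that the FitzHugh--Nagumo system has at most two limit cycles
whenever it has a single equilibrium point. Both results follow from a new
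criterion ensuring that a non-hyperbolic periodic orbit of a Li\'enard
equation has multiplicity exactly two. All the computations can be checked
by hand.
\end{abstract}

\maketitle

\section{Introduction}

The second part of Hilbert's 16th problem asks for the maximum number of
limit cycles of the planar polynomial systems of a given degree. A proof
that this number is finite has recently been presented in \cite{OAI1}, but
its value is unknown even for quadratic systems. Most of the concrete
families for which a sharp bound is available have at most one limit cycle.

Double limit cycles are one reason for this. Gasull and Giacomini show in
\cite{GasGia2021} that the Bendixson--Dulac theorem gives short proofs of
upper bounds for many families, in particular for Li\'enard equations.
However, the limit cycles counted by that theorem are hyperbolic, unless
they lie in the zero set of the auxiliary function. In a family where two
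limit cycles collide along a curve that is not explicitly known, one has to
control the second derivative of the return map. In this paper we give a
tool for doing so, and we use it to find the maximum number of limit cycles
of two classical families.

A quadratic system is called \emph{bounded} if all its orbits are bounded
for $t\ge0$. Our main result, proved in Section~\ref{se:bqs}, is the
following.

\begin{theorem}\label{th:bqs}
A bounded quadratic system has at most two limit cycles. When it has three
equilibrium points, this bound holds taking into account multiplicities.
\end{theorem}

Bounded quadratic systems were classified by Dickson and Perko in 1970
(\cite{DicPer1970}). Coll, Gasull and Llibre proved that those with one or
two equilibrium points have at most one limit cycle (\cite{CGL1987}), and
we use their result. Li, Llibre and Zhang studied the weak foci and the
bifurcations of the class (\cite{LLZ1995}). It contains weak foci of order
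two that unfold into two limit cycles, so Theorem~\ref{th:bqs} is sharp.
That two is the maximum is the conjecture on which Perko based his study of
Coppel's problem for these systems, see \cite[Sec.~4.14]{Per2001} and the
survey of Dumortier, Herssens and Perko \cite{DHP2000}. As far as we know,
no explicit upper bound was available in the case of three equilibrium
points.

The second family, studied in Section~\ref{se:lie}, is the
FitzHugh--Nagumo system (\cite{Fit1961,NAY1962})
\begin{equation}\label{eq:fhn}
\begin{cases}
\dot v=v-v^3/3-w+I,\\
\dot w=\delta(v+a-bw),
\end{cases}
\qquad a,I\in\R,\quad b,\delta>0.
\end{equation}

\begin{theorem}\label{th:fhn}
If system \eqref{eq:fhn} has a single equilibrium point, and in particular
if $b\le1$, then it has at most two limit cycles, taking into account their
multiplicities. This bound is attained.
\end{theorem}

This covers the whole range of parameters considered by FitzHugh. Earlier
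results give non-existence or uniqueness of limit cycles in parts of the
parameter space, see for instance \cite{KauSta1983,RinZho2009,Sug1991}. We
do not treat system \eqref{eq:fhn} with several equilibrium points.

To state our tool we need some notation. Consider the Li\'enard system
\begin{equation}\label{eq:lie}
\dot x=y,\qquad \dot y=-g(x)-f(x)y,
\end{equation}
with $f$ and $g$ analytic on an interval. A periodic orbit $\Gamma$ is
formed by two graphs, $y=p(x)>0$ and $y=-q(x)<0$, over an interval
$(\alpha,\beta)$ that we call its \emph{range}, together with their
endpoints. It holds that $g(\alpha)<0<g(\beta)$, and $\Gamma$ surrounds the
equilibrium points given by the zeros of $g$ in its range. By Bendixson's
criterion, $f$ changes sign in the range unless $f\equiv0$.

\begin{definition}
Let $x_0\in(\alpha,\beta)$ be a simple zero of $f$. We say that $\Gamma$
{\rm splits at} $x_0$ if $f>0$ on $(x_0,\beta)$ and one of the following
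holds:
\begin{enumerate}[(i)]
\item $f<0$ on $(\alpha,x_0)$. Then we say that $\Gamma$ has {\rm no head}.
\item There is a simple zero $x_1\in(\alpha,x_0)$ of $f$ such that $f<0$ on
$(x_1,x_0)$ and $f>0$ on $[\alpha,x_1)$. Then the part of $\Gamma$ in
$x<x_1$ is its {\rm head}.
\end{enumerate}
We denote by $\lambda_r(z)$ and $\lambda_l(z)$ the quotient $g/f$, written
as a function of $z=\int_{x_0}^xf>0$, on $(x_0,\beta)$ and on the part of
the range where $f<0$, respectively. We denote by $\lambda_h(z)$ the
quotient $-g/f$ on $(\alpha,x_1)$, written as a function of
$z=\int_x^{x_1}f>0$.
\end{definition}

\begin{theorem}\label{th:cri}
Let $\Gamma$ be a non-hyperbolic periodic orbit of \eqref{eq:lie} that
splits at $x_0$. If it has a head, assume that $\lambda_h(z)/z$ is
non-increasing. Assume also one of the following conditions:
\begin{enumerate}[(a)]
\item $g<0$ on $(\alpha,x_0)$, $\lambda_r'>0$, $\lambda_r''<0$, and
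$\lambda_l''>0$ at all points where $\lambda_l'\ge0$.
\item $\Gamma$ has a head and $\lambda_r(z)/z$ is non-increasing.
\end{enumerate}
Then $\Gamma$ is a limit cycle of multiplicity exactly two, and it attracts
from its exterior.
\end{theorem}

The main case is (a). The classical uniqueness theorems of Zhang Zhifen
(\cite{Zha1986}) and Coppel (\cite{Cop1989}) control the first derivative
of the return map through monotonicity properties of $g/f$. Here the second
derivative is controlled through convexity. In the variable $z$, each half
of $\Gamma$ solves an equation $\ddot z+\dot z+\lambda(z)=0$. When $\Gamma$
is non-hyperbolic, a single \emph{affine} function $\lambda$ reproduces the
end velocities and the duration of both halves. We show that the
corresponding linear oscillator separates them at second order.

The strategy of fitting a half-orbit with a two-parameter family of models,
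and of following the fitted parameters as the base line moves, is not ours.
As far as we know it comes from \cite{OAI2}, where, with a different family
of models, the bound two is obtained for the classical Li\'enard systems of
degree five. The odd case is due to Rychkov (\cite{Ryc1975}). No result of
\cite{OAI1,OAI2} is used here. For another approach to the half-return maps
of linear systems, see \cite{CarFer2021}.

\section{Preliminary results}\label{se:pre}

\subsection{Arches}
Consider the equation
\begin{equation}\label{eq:arch}
\ddot z+\dot z+\lambda(z)=0,
\end{equation}
with time $\tau$. An \emph{arch} over a given level is a solution that
starts at this level, goes up with $\dot z>0$ until its \emph{top} $\bar
z$, and comes back to the same level with $\dot z<0$. For each level
$z<\bar z$ we denote by $p(z)>0$ and $q(z)>0$ the ascending and descending
speeds, and by $T(z)$ the time spent above $z$. We call $(p,q,T)$ the
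\emph{data} of the arch at that level. If primes denote derivatives with
respect to $z$, then
\begin{equation}\label{eq:pqT}
p'=-1-\frac\lambda p,\qquad q'=1-\frac\lambda q,\qquad
T'=-\frac1p-\frac1q,
\end{equation}
and in consequence
\begin{equation}\label{eq:area}
(p^2-q^2)'=-2(p+q).
\end{equation}
Hence $p>q$ at every level.

Suppose that $\lambda$ is of class $\mathcal C^1$ and $\lambda(\bar z)>0$.
Then the neighbouring solutions are also arches, and at each level we can
define
\[
N=\frac{\partial T}{\partial(p^2/2)}=\frac{\eta(T)}{pq},
\]
where $\ddot\eta+\dot\eta+\lambda'(z(\tau))\eta=0$, $\eta(0)=0$ and
$\dot\eta(0)=1$. Let the subscript $\sigma$ denote the derivative with
respect to a parameter of this family of arches. By Liouville's formula,
\begin{equation}\label{eq:liou}
qq_\sigma=e^{-T}pp_\sigma.
\end{equation}
Moreover, $(pp_\sigma)'=-p_\sigma$ and
$T_\sigma'=p_\sigma/p^2+q_\sigma/q^2$ by \eqref{eq:pqT}. Therefore
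$N=T_\sigma/(pp_\sigma)$ satisfies
\begin{equation}\label{eq:N}
N'=\frac Np+\frac1{p^3}+\frac{e^{-T}}{q^3}.
\end{equation}
It will be essential that $\lambda$ does not appear in this equation.

Let now $\Gamma$ be a periodic orbit of \eqref{eq:lie} that splits at
$x_0$. For $x$ in its range, let $T_r(x)$ be the integral of $f\,\dd t$
over the part of $\Gamma$ to the right of $x$, and let $T_l(x)$ be the
integral of $-f\,\dd t$ over the part to the left. Let $N_r(x)$ and
$N_l(x)$ be their derivatives with respect to $p(x)^2/2$ along the
neighbouring arcs of orbits. When $x$ is omitted we understand that
$x=x_0$.

The change $\dd z=f\,\dd x$, $\dd\tau=f\,\dd t$ transforms \eqref{eq:lie}
into \eqref{eq:arch}, with $\lambda=g/f$ and $\dot z=y$. Hence the right
half of $\Gamma$ is an arch of $\lambda_r$ over the level $0$, with data
$(p,q,T_r)$. If there is no head, the left half is an arch of $\lambda_l$
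with data $(p,q,T_l)$. If there is a head, then $p,q,T_l,N_l$ still satisfy
\eqref{eq:pqT}--\eqref{eq:N}, with $\lambda=\lambda_l$, on the interval
$(0,z_1)$ that corresponds to $(x_1,x_0)$. After the change $(x,y)\to(-x,-y)$,
the head itself is an arch of $\lambda_h$, with data
$(q(x_1),p(x_1),-T_l(x_1))$.

These three functions $\lambda$ can be unbounded at $z=0$, with
$\lambda=O(z^{-1/2})$ and $\lambda'=O(z^{-3/2})$, and we allow this
behaviour in all that follows. Notice that $p,q,T,N$ are continuous at
$z=0$, because they are analytic in $x$.

The characteristic exponent of $\Gamma$ is $T_l-T_r$. The two halves define
two maps $p^2/2\mapsto q^2/2$ on the line $x=x_0$, and the periodic orbits
near $\Gamma$ are the zeros of their difference, right minus left. By
\eqref{eq:liou}, the derivative of this difference is $e^{-T_r}-e^{-T_l}$.
When $T_r=T_l$, its second derivative is $e^{-T_r}(N_l-N_r)$. Thus, the
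conclusion of Theorem~\ref{th:cri} is equivalent to
\begin{equation}\label{eq:goal}
N_l<N_r.
\end{equation}

\begin{lemma}\label{le:sturm}
If $\lambda(z)/z$ is non-increasing on $(0,\bar z]$, then $N(0)\ge0$.
\end{lemma}

\begin{proof}
We have $\lambda>0$ and $z\lambda'\le\lambda$. Consider the arch over a
level $z_0>0$ and put $\zeta=z-z_0$. Then $\zeta\lambda'\le\lambda$, and
while $\eta>0$,
\[
\frac{\dd}{\dd\tau}\Big(e^\tau(\dot\eta\zeta-\eta\dot\zeta)\Big)
=e^\tau\eta\,(\lambda-\zeta\lambda')\ge0.
\]
So $\eta/\zeta$ is non-decreasing and $\eta$ cannot vanish on $(0,T)$. Thus
$N(z_0)\ge0$, and we let $z_0\to0$.
\end{proof}

\subsection{Non-existence and hyperbolicity}
The next lemma is a version of well-known results, see \cite{Cop1989}. We
prove it in the form that we need.

\begin{lemma}\label{le:cop}
Let $\Gamma$ split at $x_0$, and let $J$ be the intersection of the domains
of $\lambda_r$ and $\lambda_l$.
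\begin{enumerate}[(i)]
\item The inequality $\lambda_r<\lambda_l$ cannot hold on the whole of $J$.
If $\Gamma$ has no head, neither can $\lambda_l<\lambda_r$.
\item Assume that $\Gamma$ has no head, and label its halves by $1$ and
$2$, in any order. Suppose that for some $z_0\in J$ we have
$\lambda_1<\lambda_2$ for $z<z_0$ and $\lambda_1>\lambda_2$ for $z>z_0$,
and that $\lambda_2(z)/z$ is non-increasing. Then $T_1<T_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any labelling, $p_1^2-p_2^2$ and $q_1^2-q_2^2$ vanish at $z=0$, and
\begin{align*}
(p_1^2-p_2^2)'&=-\frac{2(p_1^2-p_2^2)}{p_1+p_2}+2(\lambda_2-\lambda_1),\\
(q_1^2-q_2^2)'&=\phantom{-}\frac{2(q_1^2-q_2^2)}{q_1+q_2}
+2(\lambda_2-\lambda_1).
\end{align*}
The functions $1/p_i$ and $1/q_i$ are integrable. So, after multiplication
by factors that are positive and continuous on $\overline J$, both
differences increase where $\lambda_1<\lambda_2$ and decrease where
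$\lambda_1>\lambda_2$. Let $\mathcal A_i$ be the integral of $p_i+q_i$ over
the domain of $\lambda_i$. By \eqref{eq:area}, $\mathcal A_l=\mathcal A_r$
if there is no head. If there is a head then $\mathcal A_l>\mathcal A_r$,
because $p(x_1)<q(x_1)$.

(i) If $\lambda_1<\lambda_2$ on $J$, then $p_1>p_2$ and $q_1>q_2$ on $J$
and at its right endpoint. Hence $J$ is the domain of $\lambda_2$ and
$\mathcal A_1>\mathcal A_2$. This is a contradiction in both situations of
the statement.

(ii) If $\bar z_1\ge\bar z_2$, both differences are non-negative at $\bar
z_2$. Then they are positive on $J$, and again $\mathcal A_1>\mathcal A_2$.
Hence $\bar z_1<\bar z_2$. It follows that in the plane $(z,\dot z)$ the
two arches cross exactly once in $\dot z>0$ and once in $\dot z<0$, both
times with $z>z_0$. Between the level $0$ and the crossing points the
arch~$1$ is the faster one. The remaining arcs have the same endpoints, and
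the first one lies inside the arch~$2$.

The slope $\omega=\dot z/z$ satisfies $\dot\omega=-G_i$, where
$G_i=\omega^2+\omega+\lambda_i(z)/z$. Along the arch~$2$,
\[
\dot G_2=-(2\omega+1)G_2+(\lambda_2/z)'\,\dot z,
\]
and $G_2>0$ at the top. Integrating from the top in both directions we get
that $G_2>0$ on the whole arch. So this arch is a graph $z=Z(\omega)$, and
$z\le Z(\omega)$ inside it. On the remaining arc of the arch~$1$ we obtain
\[
\frac{\lambda_1(z)}z>\frac{\lambda_2(z)}z\ge
\frac{\lambda_2(Z(\omega))}{Z(\omega)}.
\]
Thus $G_1>G_2>0$ for equal values of $\omega$, and this arc also takes less
time than the corresponding arc of the arch~$2$.
\end{proof}

\begin{cor}\label{co:mon}
Let $\Gamma$ split at $x_0$ and have no head. Let $w$ be an increasing
coordinate on its range, with $w_0=w(x_0)$, and assume that
\[
\frac gf=h(w)\,\frac{w-\rho}{w-w_0},
\]
where $\rho\in\R$ and $h$ is positive and strictly monotone. Then $\Gamma$
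is hyperbolic. It is a repeller if $h$ increases and an attractor if $h$
decreases.
\end{cor}

\begin{proof}
The change $(x,t)\to(-x,-t)$ exchanges the two cases, so we take $h$
increasing. If $\rho\le w_0$ then $\lambda_l<h(w_0)<\lambda_r$, which
contradicts item (i) of the lemma. If $\rho>w_0$, then $\lambda_l$ is
positive and decreasing, while $\lambda_r$ is first negative and then
increasing. By item (i) their graphs cross, and item (ii) gives $T_r<T_l$.
\end{proof}

\subsection{Rotated families}
We use the following standard consequence of the theory of rotated vector
fields, see \cite{Duf1953,Per2001}.

\begin{lemma}\label{le:rot}
Replace $f$ in \eqref{eq:lie} by $f+\sigma e$, where $e(x)>0$ is analytic
and $\sigma\in\R$. Consider the periodic orbits that surround a given
equilibrium point and no other. For $\sigma=0$ there are at most two of
them, taking into account their multiplicities, provided that one of the
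following conditions holds:
\begin{enumerate}[(i)]
\item All the non-hyperbolic ones, for all values of $\sigma$, are double
and have the same exterior stability.
\item For $\sigma\ge0$ all of them are hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
Take two of these orbits for $\sigma=0$, with right endpoints
$\beta_1<\beta_2$. Periodic orbits for different values of $\sigma$ do not
meet, and the derivative with respect to $\sigma$ of the displacement map
$\Pi(\beta,\sigma)$ is negative. So the first orbit belongs to an analytic
branch $\sigma=\sigma(\beta)$ of periodic orbits which, for
$\beta_1\le\beta\le\beta_2$, stay in the closed annulus bounded by the two
given ones. This annulus has no equilibrium points, and $\sigma(\beta)$ is
bounded because $f+\sigma e$ must change sign. Hence the branch is defined
on $[\beta_1,\beta_2]$, and it contains all the periodic orbits in the
annulus.

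The critical points of $\sigma(\beta)$ correspond to the non-hyperbolic
orbits, and at them $\sigma''=-\Pi_{\beta\beta}/\Pi_\sigma$. Under (i) they
are all non-degenerate and of the same type, so there is at most one, and
$\sigma(\beta)$ has at most two zeros counted with multiplicities. Under
(ii) the zeros are simple, and three of them would give a critical point
with $\sigma>0$, which is impossible.
\end{proof}

\section{Proof of Theorem \ref{th:cri}}\label{se:cri}

\subsection{The affine model}
For $\nu\in\R$ let $S$ be the solution of $\ddot S=(1/4-\nu)S$ with
$S(0)=0$ and $\dot S(0)=1$. For $T>0$ define
\[
P=\int_0^Te^{(T-\tau)/2}S(\tau)\,\dd\tau,\qquad
Q=\int_0^Te^{-(T-\tau)/2}S(\tau)\,\dd\tau.
\]
When $\nu>1/4$ we write $\theta=T\sqrt{\nu-1/4}$.

\begin{lemma}\label{le:mod}
Fix $T>0$. The function $\nu\mapsto Q$ has a first zero $\nu_*$, and at
this zero $\pi<\theta<2\pi$. On $(-\infty,\nu_*)$ the function $P/Q$ has
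positive derivative and range $(1,\infty)$, and the function
\[
\Phi=S(T)\Big(\frac PQ-\frac QP\Big)
\]
has negative derivative.
\end{lemma}

\begin{proof}
Put $\kappa=1/4-\nu$, and assume first that $\kappa T^2>-\pi^2$. Then $S>0$
on $(0,T]$. From the product formula for the sine,
\[
\ell(\tau):=\frac{\partial\log S(\tau)}{\partial\kappa}
=\sum_{n\ge1}\frac{\tau^2}{n^2\pi^2+\kappa\tau^2}
\]
is positive and increasing in $\tau$. The functions $P,Q,P+Q,P-Q$ are
integrals of $S$ against positive weights. Hence their logarithmic
derivatives with respect to $\kappa$, say
$\ell_P,\ell_Q,\ell_{P+Q},\ell_{P-Q}$, are averages of $\ell$, and they
lie in $(0,\ell(T))$. The quotient of the weights of $Q$ and $P$ is
increasing, so $\ell_P<\ell_{P+Q}<\ell_Q$. Therefore $P/Q$ increases with
$\nu$, and
\[
\frac{\partial\log\Phi}{\partial\kappa}
=\big(\ell(T)-\ell_Q\big)+\big(\ell_{P+Q}-\ell_P\big)+\ell_{P-Q}>0.
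\]
As $\kappa\to\infty$ the mass of $S$ concentrates at $\tau=T$, so
$P/Q\to1$.

Assume now that $\pi\le\theta\le2\pi$. Put $X=T/2$, $\gamma=\cos\theta$ and
$U=-\sin\theta/\theta$. Then $S(T)=-TU$ and $0\le U<2/9$, the maximum of
$U$ being $0.217\ldots$ Integration by parts gives
\[
\nu P=e^X-\gamma+XU,\qquad \nu Q=e^{-X}-\gamma-XU.
\]
Thus $Q<0$ at $\theta=2\pi$, while $Q>0$ at $\theta=\pi$. Moreover,
\begin{equation}\label{eq:v}
v:=\frac{P-Q}{P+Q}=\frac{\sinh X+XU}{\cosh X-\gamma},\qquad
\frac PQ=\frac{1+v}{1-v},\qquad \Phi=-\frac{4TUv}{1-v^2}.
\end{equation}
It suffices to prove that $v$ and $Uv$ have positive derivative with
respect to $\theta$ while $v<1$. We have $\gamma_\theta=\theta U$ and
$U_\theta=-(\gamma+U)/\theta$, so this is clear when $\gamma+U\le0$. When
$\gamma+U>0$ the function $U$ decreases, and it is enough to consider $Uv$.
Since $\sinh X\ge X$,
\[
(\log Uv)_\theta\ge-\frac{(1+U)(\gamma+U)}{\theta U}
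+\frac{\theta U}{\cosh X-\gamma}.
\]
As $\theta^2U^2=1-\gamma^2$, we need to show that
\begin{equation}\label{eq:need}
(1+U)(\gamma+U)(\cosh X-\gamma)<1-\gamma^2.
\end{equation}
Squaring the inequality $v<1$ we get
$\gamma(\cosh X-\gamma)+UX\sinh X<(1-\gamma^2)/2$. Using also that
$\cosh X-1\le X\sinh X$ and $1+\gamma>1-U$, we obtain
\[
(\gamma+U)(\cosh X-\gamma)<\frac{1-\gamma^2}2+U(1-\gamma)
<(1-\gamma^2)\frac{1+U}{2(1-U)}.
\]
Finally, $(1+U)^2<2(1-U)$ for $0\le U\le2/9$, and \eqref{eq:need} follows.
\end{proof}

Given $p>q>0$ and $T>0$, the lemma allows us to define analytic functions
$\nu$, $\mu$ and $\cN$ of $(p,q,T)$ by the conditions $\nu<\nu_*$ and
\begin{equation}\label{eq:fit}
\frac PQ=\frac pq,\qquad \mu=\frac{pS(T)}P,\qquad
\cN=\frac{e^{-T/2}S(T)}{pq}=\frac{e^{-T/2}\,\Phi}{p^2-q^2}.
\end{equation}
The function
\begin{equation}\label{eq:xi}
\xi(\tau)=pe^{-\tau/2}S(\tau)-\mu\int_0^\tau e^{-s/2}S(s)\,\dd s
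\end{equation}
solves $\ddot\xi+\dot\xi+\mu+\nu\xi=0$, with $\xi(0)=\xi(T)=0$ and
$\dot\xi(0)=p$. Multiplying this equation by $e^{\tau/2}S(\tau)$ and
integrating, we get $-\dot\xi(T)S(T)=\mu Q=qS(T)$. So $\dot\xi(T)=-q$, by
continuity also when $S(T)=0$. Now $\dot\xi$ solves the homogeneous
equation, and so it has at most two zeros in $[0,T]$, both simple. Since it
changes sign, it has exactly one. Hence $\xi$ is an arch with data
$(p,q,T)$, and its value of $N$ is $\cN$. We call it the \emph{model} of
these data.

\begin{lemma}\label{le:lim}
If $T\to0^+$ and $(p,q)\to(p_0,q_0)$, with $p_0>q_0>0$, then $\cN\to0$ and
$\mu\to-\infty$.
\end{lemma}

\begin{proof}
We keep the notation of the previous proof. The quotient $v=(p-q)/(p+q)$
has a positive limit, and $v\le\tanh X$ whenever $S\ge0$ on $[0,T]$. Hence
$\theta>\pi$ for $T$ small, $S(T)=-TU$ and $\cN\to0$. By \eqref{eq:v},
$\cosh X-\gamma$ has exact order $X$. Therefore $\theta\to2\pi$ and
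$\cosh X-\gamma\sim1-\gamma$. Finally,
\[
\mu=-\frac{p\,\nu T}{1+v}\cdot\frac U{\cosh X-\gamma}\to-\infty,
\]
because $\nu T\to\infty$ and $U/(1-\gamma)=|\cot(\theta/2)|/\theta\to\infty$.
\end{proof}

\subsection{The slope of the model}
We also need \emph{truncated arches}. They consist of an ascending solution
of \eqref{eq:arch} up to a level $\bar z$, immediately followed by a
descending solution from that level, where now $p(\bar z)>q(\bar z)>0$.
Their data are defined as for arches. They satisfy \eqref{eq:pqT}, with
$T(\bar z)=0$, and $p>q$ at every level.

\begin{lemma}\label{le:ave}
Let $\lambda$ be continuous and piecewise $\mathcal C^1$. Consider an arch
over a level $z_0$, and let $\nu$ be given by its data at this level. Then
there is a function $K>0$ on $(z_0,\bar z)$ such that
\[
\int_{z_0}^{\bar z}\big(\lambda'(z)-\nu\big)K(z)\,\dd z=0.
\]
For a truncated arch the same holds with ``$<0$'' instead of ``$=0$''.
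\end{lemma}

\begin{proof}
We can take $z_0=0$. Let $\tau_1(z)<\tau_2(z)$ be the two times at which
the level $z$ is crossed. Since $p>q$ at every level,
\begin{equation}\label{eq:skew}
\tau_1(z)+\tau_2(z)<T,
\end{equation}
and the top is reached at a time $\tau_0<T/2$. The model $\xi$ has the same
two properties. They imply that
\begin{equation}\label{eq:skew2}
\xi(s_1)>\xi(s_2)\quad\text{whenever}\quad s_1<s_2<T
\ \text{ and }\ s_1+s_2>T.
\end{equation}
Indeed, $s_2>T/2$ is a descending time. The ascending time $s_0$ with
$\xi(s_0)=\xi(s_2)$ satisfies $s_0<T-s_2<s_1$, so $s_1\in(s_0,s_2)$. By
\eqref{eq:skew} and \eqref{eq:skew2},
\[
K(z):=\xi\big(T-\tau_2(z)\big)-\xi\big(T-\tau_1(z)\big)>0.
\]

Put $\psi(z)=\lambda(z)-\mu-\nu z$ and $\xi_*(\tau)=\xi(T-\tau)$. The
difference $D=z-\xi$ vanishes, together with its derivative, at $\tau=0$
and $\tau=T$. It satisfies $\ddot D+\dot D+\nu D=-\psi(z(\tau))$, except
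that $\dot D$ jumps at $\tau_0$ by $-j$, where $j=p(\bar z)+q(\bar z)$. The
function $\dot\xi_*$ solves the adjoint homogeneous equation. Multiplying
by it and integrating by parts we get
\[
-j\,\dot\xi_*(\tau_0)=\int_0^T\psi(z)\,\dot\xi_*\,\dd\tau
=-\int_0^T\psi'(z)\,\dot z\,\xi_*\,\dd\tau
=\int_0^{\bar z}\psi'(z)K(z)\,\dd z.
\]
Near both ends $\xi_*=O(z)$, so the singularity allowed at $z=0$ gives
convergent integrals and no boundary terms. For an arch $j=0$. For a
truncated arch $j>0$, and $\dot\xi_*(\tau_0)>0$ because $T-\tau_0>T/2$.
\end{proof}

In particular, if $\lambda$ is affine then its slope is $\nu$, and by
\eqref{eq:xi} and \eqref{eq:fit} the arch coincides with its model.

\subsection{Moving the level}
We evaluate the functions \eqref{eq:fit} on the data at the level $z$, and
we put
\[
u(z)=\lambda(z)-\mu,\qquad \Delta(z)=N(z)-\cN.
\]
By \eqref{eq:pqT}, the data move along the vector field
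$Y_0+\lambda(z)Y_1$, where
\[
Y_0=-\partial_p+\partial_q-\Big(\frac1p+\frac1q\Big)\partial_T,\qquad
Y_1=-\frac1p\,\partial_p-\frac1q\,\partial_q.
\]
The part of a model above any level is its own model. Applying
\eqref{eq:pqT} and \eqref{eq:N} to it we obtain the identities
\[
(Y_0+\mu Y_1)\mu=\nu,\qquad
(Y_0+\mu Y_1)\cN=\frac\cN p+\frac1{p^3}+\frac{e^{-T}}{q^3}.
\]
Consequently, for any solution of \eqref{eq:pqT} and \eqref{eq:N} with
$p>q>0$ and $T>0$,
\begin{equation}\label{eq:tra}
u'=\lambda'-\nu-(Y_1\mu)\,u,\qquad
\Delta'=\frac\Delta p-(Y_1\cN)\,u.
\end{equation}
Now $Y_1$ preserves $T$ and $p^2-q^2$, and $Y_1\log(p/q)=q^{-2}-p^{-2}>0$.
So Lemma~\ref{le:mod} and \eqref{eq:fit} give $Y_1\cN<0$. Hence
\begin{equation}\label{eq:sign}
\Big(\Delta\,e^{-\int\dd z/p}\Big)'\quad\text{has the sign of}\quad u.
\end{equation}

\begin{lemma}\label{le:con}
Consider an arch such that $\lambda$ is of class $\mathcal C^2$ in a
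neighbourhood of $(z_0,\bar z]$ and $\lambda(\bar z)>0$. If $\lambda''>0$
on $(z_0,\bar z)$, then $u>0$ and $\Delta<0$ on this interval. If
$\lambda''<0$, then $u<0$ and $\Delta>0$.
\end{lemma}

\begin{proof}
We take $\lambda''>0$, the other case being identical. Let
$z_n\uparrow\bar z$, and let $\lambda_n$ be equal to $\lambda$ for $z\le
z_n$ and to its tangent line at $z_n$ for $z\ge z_n$. For the arch of
$\lambda_n$ with top $\bar z$ we have $u=\Delta=0$ on $[z_n,\bar z)$. Below
$z_n$, Lemma~\ref{le:ave} gives $\lambda_n'-\nu\le0$. Integrating
\eqref{eq:tra} downwards we get $u\ge0$, and then $\Delta\le0$. Since
$\lambda_n\to\lambda$ in the $\mathcal C^1$ sense, at each fixed level
$p,q,T,N$ converge to those of the given arch. Hence $u\ge0$ and
$\Delta\le0$ for this arch.

By Lemma~\ref{le:ave} again, $\lambda'-\nu<0$. So at a zero of $u$ we would
have $u'<0$, which is impossible. Thus $u>0$, and $\Delta<0$ by
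\eqref{eq:sign}.
\end{proof}

\subsection{End of the proof}
Since $\Gamma$ is non-hyperbolic, its two halves have the same data
$(p,q,T)$ at $x_0$. Let $\nu_0$ and $\cN_0$ be the corresponding values of
$\nu$ and $\cN$. We have to prove \eqref{eq:goal}.

If $\Gamma$ has a head, Lemma~\ref{le:sturm} applied to it gives
$N_l(x_1)\le0$. Then, by \eqref{eq:N},
\begin{equation}\label{eq:neg}
N_l(x)<0\quad\text{for}\quad x_1<x\le x_0.
\end{equation}
Under condition (b), the same lemma gives $N_r\ge0$, and we are done.

Assume (a). As $\lambda_r$ is concave, it is bounded above near its top,
and so $f(\beta)>0$. Lemma~\ref{le:con} and \eqref{eq:sign} give
$N_r>\cN_0$, and Lemma~\ref{le:ave} gives $\nu_0>0$. It remains to show
that $N_l\le\cN_0$. For this we will only use the hypotheses on the left
half, and that its data at $x_0$ satisfy $p>q$, $T>0$ and $\nu_0>0$. From
now on $\lambda=\lambda_l$, and all quantities refer to the left half.
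Notice that if $\lambda'\ge0$ at some point, then $\lambda'$ is strictly
increasing from that point on.

\smallskip
\emph{Step 1. There is a level $z_*>0$ such that the part of the left half
below $z_*$ is an arch or a truncated arch with data $(p,q,T_l)$, and such
that $u>0$ and $\Delta<0$ just below $z_*$.}

Suppose that there is no head. If $f(\alpha)=0$, the inequality
$N_l\le\cN_0$ follows by continuity from the one for slightly smaller left
half-orbits. So we can assume that $f(\alpha)<0$, and we take $z_*=\bar z$.
Since $\nu_0>0$, Lemma~\ref{le:ave} shows that $\lambda'>0$ somewhere.
Hence $\lambda''>0$ just below $\bar z$, and Lemma~\ref{le:con} applies.

Suppose that there is a head. The function $p^2-q^2$ is negative on
$(\alpha,x_1]$, increasing on $(x_1,x_0)$ and positive at $x_0$. Let $x_2$
be its only zero. The function $E=T_l-\log(p/q)$ tends to $0$ as
$x\to\alpha$, and on $(\alpha,x_2)$ it satisfies
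\[
\frac{\dd E}{\dd x}=g\,\Big(\frac1{p^2}-\frac1{q^2}\Big)<0.
\]
Therefore $T_l(x_2)<0$. Since $T_l$ increases on $(x_1,x_0)$ and is
positive at $x_0$, it vanishes at a point of $(x_2,x_0)$. Let $z_*$ be the
corresponding level. There $p>q$, so below $z_*$ we have a truncated arch
with data $(p,q,T_l)$. By Lemma~\ref{le:lim} and \eqref{eq:neg}, as
$z\uparrow z_*$ the function $u$ tends to $+\infty$ and $\Delta$ has a
negative limit.

\smallskip
\emph{Step 2. It holds that $u>0$ on $(0,z_*)$.}

Otherwise, let $z_2$ be the largest zero of $u$. Then $u'(z_2)\ge0$, and by
\eqref{eq:tra}, $\nu(z_2)\le\lambda'(z_2)$. If $\lambda'(z_2)\ge0$, then
$\lambda'$ increases on $(z_2,z_*)$ and Lemma~\ref{le:ave} gives
$\nu(z_2)>\lambda'(z_2)$, a contradiction. Hence $\lambda'<0$ on $(0,z_2]$
and $\nu(z_2)<0$.

Replace the part of the orbit above $z_2$ by its model. We obtain an arch,
with the same data at the level $0$, of the function equal to $\lambda$ for
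$z\le z_2$ and to $\mu(z_2)+\nu(z_2)(z-z_2)$ for $z\ge z_2$. This function
is continuous, because $u(z_2)=0$, and all its slopes are negative. By
Lemma~\ref{le:ave}, $\nu_0<0$, which is a contradiction.

\smallskip
By both steps and \eqref{eq:sign}, $\Delta(0)<0$. So $N_l\le\cN_0<N_r$ in
all cases, and the theorem follows.\qed

\section{Li\'enard type systems}\label{se:lie}

\subsection{A family with a rational quotient $g/f$}
The next result contains the part that is common to our two applications.

\begin{prop}\label{pr:rat}
Assume that, in some increasing coordinate $s=s(x)$ and up to positive
constant factors, $f\,\dd x$ and $g/f$ are equal to
\[
\dd Z=\frac{s^2-1}{(1+\varepsilon s)^2}\,\dd s\quad\text{and}\quad
\Lambda(s)=s+d+\frac A{s-1}+\frac B{s+1},
\]
where $0\le\varepsilon<1$, $1+\varepsilon s>0$, $B>0$, and $d\ge0$ if
$A>0$. Let $\Gamma$ be a periodic orbit of \eqref{eq:lie} that surrounds a
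single equilibrium point and whose range contains $s=1$. If it has a head,
assume that $\lambda_h(z)/z$ is non-increasing. Then $\Gamma$ is either
hyperbolic, or double and attracting from its exterior.
\end{prop}

\begin{proof}
The orbit splits at $s=1$. The constant factors do not affect the
conditions that we have to check. We take $Z(1)=0$, and we let
$-1<s_l<1<s_r$ have the same value of $Z$. Then
\begin{equation}\label{eq:cross}
\frac{\Lambda(s_r)-\Lambda(s_l)}{s_r-s_l}=1+\frac A{H_1}-\frac B{H_2},
\end{equation}
where $H_1=(s_r-1)(1-s_l)$ and $H_2=(s_r+1)(s_l+1)$.

Clearly $H_1$ increases with $Z$. We claim that $H_2$ decreases, and in
particular that $H_2<4$. Put $\varphi=(s+1)^2/(1+\varepsilon s)^2$, which
is increasing for $s>-1$, and $W=(s-1)\varphi$. Then
\[
\frac{\dd\log(s+1)}{\dd Z}=\frac1W,\qquad
\frac{\dd(W^2/2)}{\dd Z}=\varphi(s)\Big(s+1+
\frac{2(1-\varepsilon)(s-1)}{1+\varepsilon s}\Big).
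\]
The last expression is greater than $2\varphi(1)$ for $s>1$ and smaller for
$-1<s<1$. So $W(s_r)>-W(s_l)>0$, and the claim follows.

\emph{Case $A>0$.} On $s>1$ the function $Z$ is convex, so $(s+d)/Z$
decreases, and so does $\Lambda/Z$. If $\Gamma$ has a head we apply
Theorem~\ref{th:cri} with condition (b). If not, we notice that the
right-hand side of \eqref{eq:cross} is strictly decreasing in $Z$. By
Lemma~\ref{le:cop}, with $\lambda_2=\lambda_r$, the orbit is hyperbolic.

\emph{Case $A\le0$.} If $B\ge4$ then \eqref{eq:cross} is negative, in
contradiction with Lemma~\ref{le:cop}(i). So $B<4$, and we check condition
(a) of Theorem~\ref{th:cri}. Since $g\le0$ at $s=1$ and $g$ has a single
zero in the range, $g<0$ for $s<1$. Moreover,
\[
\Lambda_s=1-\frac A{(s-1)^2}-\frac B{(s+1)^2}>0\quad\text{for}\quad s>1,
\]
so $\lambda_r'>0$. Differentiating
$\dd\Lambda/\dd Z=(1+\varepsilon s)^2\Lambda_s/(s^2-1)$ we get
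\[
\frac{\dd^2\Lambda}{\dd Z^2}=\frac{2(1+\varepsilon s)^3}{(s^2-1)^3}\,
R_{A,B}(s),
\]
where
\[
R_{A,B}=-(s+\varepsilon)\Lambda_s+(1+\varepsilon s)
\Big(\frac{A(s+1)}{(s-1)^2}+\frac{B(s-1)}{(s+1)^2}\Big).
\]
Thus we need that $R_{A,B}<0$ for $s>1$, and also at the points of $(-1,1)$
where $\Lambda_s\le0$.

If $-1<s<-\varepsilon$ and $\Lambda_s\le0$, this is evident. If
$s\ge-\varepsilon$ and $s\ne1$, the coefficient of $A$ in $R_{A,B}$ is
positive. Hence
\begin{align*}
R_{A,B}\le R_{0,B}&=\Big(1-\frac B4\Big)R_{0,0}+\frac B4\,R_{0,4}\\
&=-\Big(1-\frac B4\Big)(s+\varepsilon)
-\frac B4\,\frac{(s-1)^2(s+4-3\varepsilon)}{(s+1)^2}<0.\qedhere
\end{align*}
\end{proof}

\subsection{The FitzHugh--Nagumo system}

\begin{proof}[Proof of Theorem \ref{th:fhn}]
In the variables $x=v$, $y=\dot v$, system \eqref{eq:fhn} has the form
\eqref{eq:lie}, with
\[
f(x)=x^2-m,\qquad g(x)=\delta\Big(\frac b3x^3+(1-b)x+a-bI\Big),
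\]
and $m=1-\delta b$. By hypothesis $g$ has a single real zero. By
Lemma~\ref{le:rot}(i), with $e=1$, it suffices to prove that for this $g$
and for every $m\in\R$, each periodic orbit $\Gamma$ is either hyperbolic,
or double and attracting from its exterior.

For $m\le0$ there are no periodic orbits. For $m>0$ we put $x=\sqrt m\,s$.
We obtain the expressions of Proposition~\ref{pr:rat} with
$\varepsilon=d=0$, where $A$ and $B$ have the signs of $g(\sqrt m)$ and
$-g(-\sqrt m)$, respectively. Changing $x$ into $-x$ if necessary, we can
assume that $B>0$ and that the range of $\Gamma$ contains $s=1$. Indeed, if
the zero of $g$ is in $|s|<1$, then $A,B>0$ and the range contains one of
the points $s=\pm1$. Otherwise we place this zero in $s\ge1$, and then the
range, which contains it and a zero of $f$, contains $s=1$.

Here $Z(2)=Z(-1)$, so $s_r<2$ and $H_1<2$. If $A\le-2$, the expression
\eqref{eq:cross} is negative, which contradicts Lemma~\ref{le:cop}(i).
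Hence $2+A+B>0$. On the head put $s=-1-\zeta$. Up to a positive factor,
\[
\frac{\lambda_h}z=\frac1{(\zeta+2)(\zeta+3)}
\Big(1+\frac3\zeta+\frac{2+A+B}{\zeta^2}+\frac{2B}{\zeta^3}\Big),
\]
which decreases for $\zeta>0$. So Proposition~\ref{pr:rat} applies, and the
upper bound follows.

That two limit cycles occur is well known. For instance, take $b=3/4$,
$\delta$ small, and $I$ such that $g(\sqrt m)=0$. The equilibrium point is
a weak focus, and it is a repeller because $f'g''-f''g'>0$ there. Since all
forward orbits enter a fixed compact set, it is surrounded by an attracting
limit cycle. A Hopf bifurcation gives a second one.
\end{proof}

\section{Bounded quadratic systems}\label{se:bqs}

We use the following three known results.
\begin{enumerate}[(A)]
\item (\cite{DicPer1970}, see also \cite[Sec.~4.14]{Per2001}) After an
affine change of variables and a rescaling of time, a bounded quadratic
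system either has one equation of the form $\dot x=a_{11}x$ or
$\dot y=a_{22}y$, and hence no periodic orbits, or it is
\[
\dot x=a_{11}x+a_{12}y+y^2,\qquad \dot y=a_{21}x+a_{22}y-xy+cy^2,
\]
with $a_{11}\le0$ and $|c|<2$.
\item (\cite{CGL1987}) A bounded quadratic system with one or two
equilibrium points has at most one limit cycle.
\item (\cite{Cop1966}) A periodic orbit of a quadratic system surrounds
exactly one equilibrium point.
\end{enumerate}

\subsection{Reduction to a Li\'enard system}
Putting $w=y-a_{21}$ and taking as $v$ a suitable translate of $x$, the
system in (A) becomes
\begin{equation}\label{eq:bqs}
\begin{cases}
\dot v=-av+w^2+b_1w+b_0,\\
\dot w=k-vw+cw^2,
\end{cases}
\qquad a\ge0.
\end{equation}
The line $w=0$ is either invariant or without contact, so periodic orbits
do not meet it. The change $w\to-w$ replaces $(k,c,b_1)$ by $(-k,-c,-b_1)$.
Hence it suffices to study the half-plane $w>0$, for both signs of $k$.
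There, in the variables $x=\log w$ and $y=\dot w/w$, the system has the
form \eqref{eq:lie}, with
\begin{equation}\label{eq:fg}
f=\frac{k+aw-cw^2}w,\qquad g=\frac{C(w)}w,
\end{equation}
where $C(w)=w^3+(b_1-ac)w^2+b_0w-ak$. The equilibrium points outside $w=0$
correspond to the non-zero real roots of $C$.

In the next two subsections we assume that $a>0$, $k\ne0$ and
\[
C(w)=(w-\rho_1)(w-\rho_2)(w-\rho_3),\quad \rho_1<\rho_2<\rho_3,\quad
\rho_1\rho_2\rho_3=ak.
\]
By (C), the range of a periodic orbit in $w>0$ contains exactly one root of
$C$. As $g$ passes from negative to positive there, this root is $\rho_1$
or $\rho_3$. We will apply Lemma~\ref{le:rot} with $e=w$. This replaces $c$
by $c-\sigma$, and keeps $a$, $k$ and $C$ fixed.

\subsection{The case $k<0$}

\begin{prop}\label{pr:neg}
If $k<0$, there are at most two periodic orbits in $w>0$, taking into
account their multiplicities. If moreover $c\le0$, there is at most one,
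and it is hyperbolic.
\end{prop}

\begin{proof}
Let $\Gamma$ be a periodic orbit. Then $\rho_1<0<\rho_2<\rho_3$, and its
range contains $\rho_3$ and lies in $w>\rho_2$. We will use several times
that
\begin{equation}\label{eq:h}
\frac{(w-\rho_1)(w-\rho_2)}{w-w_*}\ \text{ is positive and increasing on }
w>\rho_2,\ \text{ if } w_*\le\rho_2.
\end{equation}

Let $c\le0$. The numerator of $f$ has one positive root and, if $c<0$, one
negative root. So $\Gamma$ splits at the positive one and has no head.
Corollary~\ref{co:mon} applies with $\rho=\rho_3$ and $h$ increasing, by
\eqref{eq:h} if $c<0$, and because $h=(w-\rho_1)(w-\rho_2)/a$ if $c=0$. All
the periodic orbits are hyperbolic repellers around the same equilibrium
point, so there is at most one.

Let $c>0$. Since $f$ changes sign, $wf=-c(w-w_1)(w-w_2)$ with
$0<w_1<w_2$. By Lemma~\ref{le:rot}(i), it suffices to prove that $\Gamma$
is either hyperbolic, or double and repelling from its exterior. On
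$(\rho_2,w_2)$ we can write
\begin{equation}\label{eq:h1}
\frac gf=h(w)\,\frac{w-\rho_3}{w-w_1},\qquad
h(w)=\frac{(w-\rho_1)(w-\rho_2)}{c\,(w_2-w)},
\end{equation}
and $h$ is positive and increasing. If the range of $\Gamma$ does not
contain $w_2$, then $\Gamma$ splits at $w_1$, has no head, and is
hyperbolic by Corollary~\ref{co:mon}.

Assume now that the range contains $w_2$. We reverse time, which changes
the sign of $f$. Then $\Gamma$ splits at $w_2$. There are three
possibilities.

If $w_1\le\rho_2$, there is no head, and $\Gamma$ is hyperbolic by
Corollary~\ref{co:mon} and \eqref{eq:h}.

If $\rho_3\le w_1$, the range contains $w_1$ and $w_2$. After the change
$(x,y)\to(-x,-y)$, the orbit splits at $w_1$ and has a head. The
corresponding functions $\lambda_r$ and $\lambda_l$ are given by
\eqref{eq:h1} on $w<w_1$ and on $(w_1,w_2)$, respectively. So
$\lambda_r<h(w_1)<\lambda_l$, in contradiction with
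Lemma~\ref{le:cop}(i).

Finally, let $\rho_2<w_1<\rho_3$. Let $s$ be the affine function of $w$
that sends $w_1,w_2$ to $-1,1$. Then $w$ is a positive multiple of
$1+\varepsilon s$, with $\varepsilon=(w_2-w_1)/(w_2+w_1)$. Since
\[
f\,\dd x=\frac{c\,(w-w_1)(w-w_2)}{w^2}\,\dd w,\qquad
\frac gf=\frac{C(w)}{c\,(w-w_1)(w-w_2)},
\]
we have the expressions of Proposition~\ref{pr:rat}, with
$d=-s(\rho_1)-s(\rho_2)-s(\rho_3)$. Here $B>0$, because $C(w_1)<0$. If
$A>0$ then $s(\rho_3)<1$, and so $d>1$. On the head,
$\lambda_h=h(w)(\rho_3-w)/(w_1-w)$ is positive and increases with $w$.
Hence it decreases with $z$, and so does $\lambda_h/z$. The proposition
applies, and going back to the original time we get the desired conclusion.
\end{proof}

\subsection{The case $k>0$}
This is the only place where the condition $c<2$ is needed. When $c\le0$ we
have $f>0$ on $w>0$, and there are no periodic orbits there. When $c>0$,
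the numerator of $f$ has a positive root and a negative one, which we
denote by $w_-$.

\begin{prop}\label{pr:pos}
If $k>0$ and $0<c<2$, there are at most two periodic orbits in $w>0$, and
they are hyperbolic. If moreover $w_-\le\rho_2<0$, there is at most one.
\end{prop}

\begin{proof}
A rescaling of $v$, $w$ and $t$, which does not change $c$, places the
positive root at $w=1$. We write $w_-=-m$ and $D(w)=(w-1)(w+m)$. Then
$wf=-cD$, $a=c(1-m)$ and $k=cm$. So $0<m<1$ and
\begin{equation}\label{eq:prod}
0<\rho_1\rho_2\rho_3=c^2m(1-m)<4m(1-m).
\end{equation}
We reverse time. Then every periodic orbit $\Gamma$ splits at $w=1$, has no
head, and $g/f=\Lambda/c$, $z=cZ$, where
\[
\Lambda=\frac CD=w+d+\frac A{w-1}+\frac B{w+m},\qquad
\frac{\dd Z}{\dd w}=\frac{D}{w^2},\quad Z(1)=0,
\]
for some constants $d,A,B$. Since all the ranges contain $w=1$ and none
contains $\rho_2$, all the periodic orbits surround the same equilibrium
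point.

If it corresponds to $\rho_1$, then $\Gamma$ is hyperbolic by
Corollary~\ref{co:mon}, because $(\rho_2-w)(\rho_3-w)/(w+m)$ is positive
and decreasing on $(0,\rho_2)$. If it corresponds to $\rho_3$ and
$-m\le\rho_2$, the same corollary applies by \eqref{eq:h}. In both cases
all the periodic orbits have the same stability, so there is at most one.
This proves the last assertion of the statement.

It remains to study the case $\rho_1<\rho_2<-m<0<\rho_3$. Suppose first
that $\rho_3\ge1$. Then $A=C(1)/(1+m)\le0$ and, by \eqref{eq:prod},
\[
B=\frac{(|\rho_1|-m)(|\rho_2|-m)(\rho_3+m)}{1+m}<\rho_1\rho_2\rho_3<4m(1-m).
\]
As $(w+m)^2\ge4mw$, for $0<w\ne1$ we get
\[
\frac{\dd(\Lambda-Z)}{\dd w}
=\frac{1-m}w+\frac m{w^2}-\frac A{(w-1)^2}-\frac B{(w+m)^2}>0.
\]
Hence $\lambda_l'<1/c^2<\lambda_r'$. By Lemma~\ref{le:ave}, the two halves
of $\Gamma$ have different values of $\nu$, and so different data. Thus
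$T_l\ne T_r$, and $\Gamma$ is hyperbolic.

Suppose now that $\rho_3<1$. We show that $\Gamma$ cannot exist. By
Lemma~\ref{le:cop}(i) there would be points $0<w_l<1<w_r$ with
$Z(w_l)=Z(w_r)$ and $\Lambda(w_l)=\Lambda(w_r)=:L$. The monic cubic $C-LD$
vanishes at $w_l$ and $w_r$ and is positive at $1$, so its third root
satisfies $w_3>1$. The sum and the product of its roots give
\begin{gather*}
L=w_l+w_r+w_3-\rho_1-\rho_2-\rho_3>w_r,\\
w_lw_r<w_lw_rw_3=\rho_1\rho_2\rho_3-mL<4m(1-m)-mw_r.
\end{gather*}
On the other hand, dividing the equality $Z(w_r)-Z(w_l)=0$ by $w_r-w_l$,
\[
1=(1-m)\frac{\log(w_r/w_l)}{w_r-w_l}+\frac m{w_lw_r}
>\frac{1-m}{w_r}+\frac m{w_lw_r}.
\]
By the Cauchy--Schwarz inequality,
\[
4(1-m)>\Big(w_r+\frac{w_lw_r}m\Big)\Big(\frac{1-m}{w_r}+\frac m{w_lw_r}\Big)
\ge\big(\sqrt{1-m}+1\big)^2>4(1-m),
\]
a contradiction.

We have proved that all the periodic orbits in $w>0$ are hyperbolic for
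every $c<2$. By Lemma~\ref{le:rot}(ii) there are at most two of them.
\end{proof}

\subsection{Proof of Theorem \ref{th:bqs}}
By (A) and (B), we only need to consider system \eqref{eq:bqs} with
$|c|<2$ and more than two equilibrium points.

Let $k=0$, so that $f=a-cw$. If $ac=0$, then on each half-plane $f$ either
does not vanish or is identically zero, and there are no limit cycles.
Otherwise we can assume that $c>0$. Then all the periodic orbits lie in
$w>0$. There is exactly one equilibrium point on $w=0$, so
$g=(w-\rho_-)(w-\rho_+)$ with $\rho_-<\rho_+$, and the periodic orbits lie
in $w>\rho_-$. After reversing time, Corollary~\ref{co:mon} applies with
$h=(w-\rho_-)/c$. Hence there is at most one limit cycle, and it is
hyperbolic.

Let $k\ne0$. We can assume that $k>0$. The cubic $C$ has three different
non-zero real roots, and therefore $a>0$. Recall that the half-plane $w<0$
corresponds to the parameters $(-k,-c)$.

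If $c\le0$, there are no periodic orbits in $w>0$. By
Proposition~\ref{pr:neg} there are at most two in $w<0$, taking into
account their multiplicities.

If $c>0$, by Propositions~\ref{pr:neg} and~\ref{pr:pos} all the periodic
orbits are hyperbolic, at most one lies in $w<0$, and at most two lie in
$w>0$. Suppose that there is one in $w<0$. Then $\rho_1<\rho_2<0$. Its
projection on the $w$-axis contains $\rho_1$ and $w_-$ but not $\rho_2$, so
$w_-<\rho_2$. By the last assertion of Proposition~\ref{pr:pos}, there is
at most one periodic orbit in $w>0$. In all cases the total number is at
most two.\qed

\end{document}
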